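\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Boundedness theorems for the Selmer ranks of Fermat and Dwork hypersurfaces in cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that the central Bloch--Kato Selmer groups of every diagonal hypersurface of $p$-power degree have bounded dimension in the $p$-cyclotomic tower over any $p$-extension of an abelian field. We prove the same for the Dwork hypersurfaces of degree $p$ which are $p$-adically close to the Fermat hypersurface, and for all products of these varieties. This establishes for them the generalization to algebraic cycles of Mazur's conjecture on the growth of ranks. Both results follow from a general criterion, which asks that the Hodge--Tate filtration be transverse to its complex conjugate in characteristic $p$. The proof uses no Euler system, and no hypothesis of ordinarity or good reduction.
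\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be an odd prime, let $L$ be a number field, and let $Z$ be a smooth projective variety over $L$. For an integer $i\geq 1$, put
\[
V_i(Z)=H^{2i-1}(Z_{\ov{\BQ}},\BQ_p(i)).
\]
The $p$-adic Abel--Jacobi map sends homologically trivial cycles of codimension $i$ on $Z$ to $H^1(L,V_i(Z))$. Bloch and Kato \cite{BK} predict that the dimension of the Selmer group $H^1_f(L,V_i(Z))$ is the order of vanishing of the $L$-function of $H^{2i-1}(Z)$ at its centre. The central value is expected to vanish for only finitely many twists by Dirichlet characters of $p$-power conductor. One therefore expects that
\begin{equation}\label{conj}
\dim H^1_f(L(\mu_{p^n}),V_i(Z))\ \text{ is bounded as } n\to\infty .
\end{equation}
For $i=1$, this is the Selmer group form of Mazur's conjecture \cite{Ma} on abelian varieties in cyclotomic towers (see \cite{Gr}, \S1). The corresponding assertion for elliptic modular forms over abelian fields follows from the theorems of Kato \cite{Ka} and Rohrlich \cite{Ro}. For most motives of higher rank, neither the Euler system nor the non-vanishing theorem is available.

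We say that $L$ is \emph{$p$-admissible} if it lies in a finite Galois extension of $p$-power degree of some abelian number field. A \emph{diagonal hypersurface} of degree $p^m$ over $L$ is a variety
\[
a_0x_0^{p^m}+\dots+a_lx_l^{p^m}=0\quad\text{in }\BP^l,\qquad l\geq2,\ \ a_0,\dots,a_l\in L^\times .
\]

\begin{thm}\label{t1}
Let $L$ be $p$-admissible, and let $Z$ be any finite product of diagonal hypersurfaces over $L$ whose degrees are powers of $p$. Then \eqref{conj} holds for every $i$. Moreover, the Abel--Jacobi images of all homologically trivial cycles of codimension $i$ on $Z$ defined over $L(\mu_{p^\infty})$ span a $\BQ_p$-vector space of finite dimension.
\end{thm}

\begin{cor}\label{c1}
Let $J$ be the Jacobian of a diagonal plane curve of degree $p^m$ over a $p$-admissible field $L$. Then the rank of $J(L(\mu_{p^n}))$, and the $\BZ_p$-corank of the $p$-primary Tate--Shafarevich group of $J$ over $L(\mu_{p^n})$, are both bounded as $n\to\infty$.
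\end{cor}

\noindent The corollary is the case $i=1$, since the two numbers in it add up to the dimension in \eqref{conj}. The prime $p$ need not be regular. For the Fermat Jacobians, Ellenberg (\cite{El}, Proposition 4.2) had obtained the bound $O(p^n)$ for the rank.

The motives in Theorem \ref{t1} have complex multiplication, but the method does not depend on this. Consider the Dwork family of Calabi--Yau hypersurfaces
\begin{equation}\label{dwork}
Z_\lambda:\quad x_1^p+\dots+x_p^p=p\lambda\,x_1\cdots x_p\qquad(\lambda^p\neq1).
\end{equation}
Its middle cohomology has a summand of rank $p-1$ whose monodromy is Zariski dense in $\mathrm{Sp}_{p-1}$ (see \cite{Kz}).

\begin{thm}\label{t2}
Let $K$ be an abelian number field. There is a neighbourhood $\mathcal U$ of $0$ in $K\otimes\BQ_p$ with the following property. For every $p$-admissible field $L\supset K$, the conclusions of Theorem \ref{t1} hold for each $Z_\lambda$ with $\lambda\in K\cap\mathcal U$. They also hold for every finite product of such varieties and of diagonal hypersurfaces of $p$-power degree over $L$.
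\end{thm}

We deduce both theorems from one result about Galois representations. Write $C$ for the completion of $\ov{\BQ}_p$. Let $E\subset C$ be a finite extension of $\BQ_p$, with ring of integers $\CO$, uniformizer $\pi$ and residue field $k$. Let $K$ be an abelian number field, with complex conjugation $c$. Let $V$ be a representation of $G_K$ over $E$ which is finitely ramified, and de Rham at the primes above $p$. We assume that $V$ has a stable lattice $T$ such that
\begin{equation}\label{triv}
G_K\text{ acts trivially on }\ov T=T/\pi T .
\end{equation}
An embedding $\tau:K\to C$, once extended to $\ov{\BQ}$, gives a Hodge--Tate decomposition
\begin{equation}\label{HT}
V\otimes_EC=\bigoplus_{h\in\BZ}V_{\tau,h},
\end{equation}
where $\BQ_p(1)$ has Hodge--Tate weight $1$. Define $W^i_\tau\subset\ov T\otimes_k\ov{\BF}_p$ to be the reduction of
\[
(T\otimes_{\CO}\CO_C)\cap\bigoplus_{h\geq i}V_{\tau,h}.
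\]
By \eqref{triv}, this subspace does not depend on the extension of $\tau$. Thus the filtrations belonging to different embeddings lie in the same vector space, and can be compared.

\begin{thm}\label{main}
Assume \eqref{triv}, and assume that $W^1_\tau\cap W^1_{\tau c}=0$ for every $\tau:K\to C$. Then $\dim H^1_g(K(\mu_{p^n}),V)$ is bounded as $n\to\infty$.
\end{thm}

\noindent Here $H^1_g\supset H^1_f$ is the larger of the Bloch--Kato groups, whose definition is recalled in \S2.

The closest earlier argument is that of Greenberg (\cite{Gr}, Proposition 5.10) and Greenberg--Vatsal \cite{GV}. They use the Ferrero--Washington theorem \cite{FW} to bound the Selmer group of an elliptic curve which is ordinary at $p$ and has a rational $p$-isogeny, under a parity condition on its kernel. Coates and Sujatha \cite{CS} use the same theorem for the fine Selmer group. Our global argument in \S3 is of this kind, and the hypothesis of Theorem \ref{main} takes the place of the parity condition. At unramified primes of good supersingular reduction, Lei and Ponsinet \cite{LP} give a criterion for bounded rank which assumes that certain signed Selmer groups are cotorsion.

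The new step is local, and occupies \S4 and \S5. Starting from the reciprocity law of Cherbonnier and Colmez \cite{CC2}, we show that, for any de Rham representation satisfying \eqref{triv}, the Bloch--Kato condition at a highly ramified character is controlled by the subspaces $W^1_\tau$. Theorem \ref{main} is proved in \S6, and applied to hypersurfaces in \S7.

We do not prove \eqref{conj} in general. In particular, we say nothing about these hypersurfaces in the towers attached to primes other than $p$, nor about the complex $L$-values themselves. The neighbourhood $\mathcal U$ is not made explicit.

\section{Notation and preliminaries}

We normalize the absolute value of $C$ by $|p|=p^{-1}$, and give vectors and matrices the maximum norm. Put $N=\dim_EV$. Let $S$ be any finite set of places of $\BQ$ containing $p$, $\infty$, and the primes above which $V$ or the fields considered are ramified. For a number field $L$, we write $G_S(L)$ for the Galois group of its maximal extension unramified outside $S$, and put
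\[
H^1_g(L,V)=\ker\Bigl(H^1(G_S(L),V)\to\bigoplus_{v\mid p}H^1(L_v,V\otimes_{\BQ_p}B_{\dR})\Bigr).
\]
By Kato's formula (see \cite{Be}, Chapter II), this is the kernel of the dual exponential maps $\exp^*$ at the primes above $p$. Restriction to a finite extension is injective on these groups.

Neither the hypotheses nor the subspaces $W^i_\tau$ change when we enlarge $E$, or replace $K$ by a larger abelian field. Choose $M$ prime to $p$ such that $K\subset\BQ(\mu_{Mp^\infty})$, and put
\[
F=\BQ(\mu_M),\qquad K_n=F(\mu_{p^n}),\qquad K_\infty=\bigcup_nK_n .
\]
It is enough to prove Theorem \ref{main} for the fields $K_n$. Fix a compatible system $(\varepsilon_n)$ of primitive $p^n$-th roots of unity. We assume that $\mu_M\subset E$, so that
\[
R=\CO_F\otimes_{\BZ}\CO=\prod_{\nu:F\to E}\CO .
\]
If $f$ is a series with coefficients in $R$, we write $f_\nu$ for its component at $\nu$. Put $\ov R=R/\pi R$, and let $\sigma\in\Gal(F/\BQ)$ be the Frobenius at $p$. Throughout, $r\geq1$ is an integer with $K\subset K_r$, which will be fixed in \S5, and
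\[
\Gamma=\Gal(K_\infty/K_r)=1+p^r\BZ_p,\qquad \Gamma_n=1+p^n\BZ_p,\qquad d=\tfrac12[K_r:\BQ],\qquad s=Nd .
\]

For the applications, we use a stronger form of our hypothesis. We call $V$ \emph{residually pure of weight $w$} if, after enlarging $E$, it has a lattice $T$ satisfying \eqref{triv} with the following property. For each $\tau$ there is a grading $\ov T\otimes\ov{\BF}_p=\bigoplus_hI^h_\tau$ such that, for all $i$,
\begin{equation}\label{pure}
W^i_\tau=\bigoplus_{h\geq i}I^h_\tau,\qquad W^i_{\tau c}=\bigoplus_{-w-h\geq i}I^h_\tau .
\end{equation}
When $w=-1$, the spaces $W^1_\tau$ and $W^1_{\tau c}$ are then complementary, so Theorem \ref{main} applies. If $\mu_p\subset K$, then $\BQ_p(1)$ is residually pure of weight $-2$.

\begin{lem}\label{tensor}
Residual purity is preserved by direct sums of representations of equal weight. It is preserved by tensor products, under which the weights add. Every representation of $G_K$ which factors through a finite $p$-group is residually pure of weight $0$.
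\end{lem}

\begin{proof}
The assertion on sums is clear. Since $\CO_C$ is a valuation ring, the filtration induced on $T\otimes\CO_C$ is by direct summands. Its reduction is therefore compatible with tensor products, and we may take the tensor product of the gradings.

For a finite $p$-group, choose a basis of a stable lattice in which the group is upper unitriangular modulo $\pi$. Multiply the $i$-th basis vector by $\pi^{i/N}$. Every matrix then becomes congruent to $1$ modulo $\pi^{1/N}$. As all the Hodge--Tate weights are $0$, \eqref{pure} holds with $w=0$.
\end{proof}

\section{Global classes for the tower $K_\infty/K_r$}

For a compact Galois module $A$, put $\bH^i(A)=\varprojlim_nH^i(G_S(K_n),A)$, the limit being taken under corestriction.

\begin{lem}\label{fw}
The $\BF_p[[\Gamma]]$-module $\bH^1(\mu_p)$ is finitely generated of rank $d$. The groups $\bH^2(\mu_p)$ and $(1-c)\bH^1(\mu_p)$ are finite. So is the kernel of the localization of $\bH^1(\mu_p)$ at the primes above $p$.
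\end{lem}

\begin{proof}
By \cite{FW}, the $p$-rank of the class group of $K_n$ is bounded. The number of finite primes of $K_n$ above $S$ is also bounded. Now $H^2(G_S(K_n),\mu_p)$ is an extension of a subgroup of the sum of the local Brauer groups $\mathrm{Br}(K_{n,v})[p]$, for $v$ above $S$, by the $S$-class group modulo $p$. It therefore has bounded order, and $\bH^2(\mu_p)$ is finite. The Euler characteristic formula gives $\dim H^1(G_S(K_n),\mu_p)=dp^{n-r}+O(1)$. The assertion on the rank follows from the exact sequence
\[
0\to\bH^1(\mu_p)_{\Gamma_n}\to H^1(G_S(K_n),\mu_p)\to\bH^2(\mu_p)^{\Gamma_n}\to0 .
\]

By Kummer theory, $H^1(G_S(K_n),\mu_p)$ is an extension of the $p$-torsion of the $S$-class group by the $S$-units modulo $p$-th powers. Since $K_n$ is a CM field, the minus part of the latter group has bounded order. Hence $(1-c)\bH^1(\mu_p)$ is finite.

Finally, the classes which are trivial above $p$ cut out an elementary abelian $p$-extension of $K_n$, which is ramified at boundedly many primes, all tamely. Its degree is thus bounded, which proves the last assertion.
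\end{proof}

Let $D$ be the direct sum, over the primes $v\mid p$ of $K_r$, of the $(\varphi,\Gamma)$-modules of $T|_{G_{K_{r,v}}}$. It is free of rank $N$ over the $\pi$-adic completion of $R((X))$. On this ring $\varphi$ acts by $\sigma$ and by $1+X\mapsto(1+X)^p$, and $\gamma\in\Gamma$ acts by $1+X\mapsto(1+X)^\gamma$. As a $\varphi$-module, $D$ does not depend on $r$. We fix a basis of $T$. By \eqref{triv}, it gives an identification
\begin{equation}\label{Dbar}
D/\pi D=\ov R((X))^N .
\end{equation}
Let $\psi$ be the usual left inverse of $\varphi$. By Fontaine's theorem (\cite{CC2}, \S II.1), there is a canonical isomorphism
\begin{equation}\label{font}
\bigoplus_{v\mid p}\varprojlim_nH^1(K_{n,v},T)\simeq D^{\psi=1}.
\end{equation}
It holds for torsion coefficients too, and is functorial. Thus each $z\in\bH^1(T)$ gives an element of $D^{\psi=1}$, whose image in \eqref{Dbar} we denote by $\ov f(z)$.

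Let $c$ act on $R[[X]]$ and $\ov R((X))$ through its action on $F$ and by $1+X\mapsto(1+X)^{-1}$.

\begin{prop}\label{global}
There exist $z_1,\dots,z_s\in\bH^1(T)$ such that the series $\ov f_i=\ov f(z_i)$ lie in $\ov R[[X]]^N$ and satisfy $c\ov f_i=-\ov f_i$, and such that $(1-\varphi)\ov f_1,\dots,(1-\varphi)\ov f_s$ are linearly independent over $k[[\Gamma]]$.
\end{prop}

\begin{proof}
Using $\varepsilon_1$, identify the $G_{K_r}$-module $\ov T$ with $\mu_p\otimes k^N$. By Lemma \ref{fw}, $\bH^1(\ov T)$ has rank $s$, and $\bH^2(T)/\pi$ is finite. Nakayama's lemma shows that $\bH^2(T)$ is finitely generated over $\CO$, so that its $\pi$-torsion is finite. Hence the image of $\bH^1(T)$ has finite index in $\bH^1(\ov T)$.

The classes fixed by $c$ also form a submodule of finite index. For $\mu_p$, the isomorphism \eqref{font} commutes with all of $\Gal(K_\infty/\BQ)$, because it is canonical. Since $c$ inverts $\varepsilon_1$, the series $\ov f$ attached to a class fixed by $c$ satisfies $c\ov f=-\ov f$.

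The operator $\psi$ takes a pole of order $m$ to one of order at most $\lceil m/p\rceil$. Thus a series fixed by $\psi$ has at most a simple pole, and the classes whose series have no pole again form a submodule of finite index.

Choose $s$ independent elements in the intersection of these three submodules, and lift them to $\bH^1(T)$. They remain independent after applying localization and $1-\varphi$, since both maps have finite kernel.
\end{proof}

As $p$ is odd, we can lift $\ov f_i$ to $g_i\in R[[X]]^N$ with $cg_i=-g_i$. For $b=(b_i)\in\CO_C^s$, let $\mu_{b,\nu}$ be the $\CO_C^N$-valued measure on $\BZ_p$ such that
\[
\sum_ib_i\,g_{i,\nu}(X)=\int_{\BZ_p}(1+X)^x\,d\mu_{b,\nu}(x).
\]
For $a\in\BZ_p^\times$ and a character $\chi:\Gamma\to C^\times$ of finite order, define
\begin{equation}\label{mellin}
m_{\nu,a}(b,\chi)=\int_{a\Gamma}\chi^{-1}(x/a)\,d\mu_{b,\nu}(x)\in\CO_C^N .
\end{equation}
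Changing $a$ within $a\Gamma$ multiplies this vector by a root of unity. The relation $cg_i=-g_i$ gives
\begin{equation}\label{sym}
m_{\nu c,-a}(b,\chi)=-m_{\nu,a}(b,\chi).
\end{equation}

\begin{cor}\label{large}
Let $\delta<1$. For all $\chi$ of sufficiently large order, and all $b$ with $|b|=1$, we have $|m_{\nu,a}(b,\chi)|>\delta$ for some pair $(\nu,a)$.
\end{cor}

\begin{proof}
The involution $(\nu,a\Gamma)\mapsto(\nu c,-a\Gamma)$ acts freely on the $2d$ pairs $(\nu,a\Gamma)$. Choose one pair from each orbit. Restrict the measure of $g_{i,\nu}$ to $a\Gamma$ for each chosen pair, and translate it to $\Gamma$. This gives the $i$-th column of an $s\times s$ matrix $\mathbf M$ over $\CO[[\Gamma]]$.

The series $(1-\varphi)\ov f_i=(1-\varphi\psi)\ov f_i$ corresponds to the restriction of the measure of $\ov f_i$ to $\BZ_p^\times$. A $k[[\Gamma]]$-linear relation among the columns of $\mathbf M$ modulo $\pi$ would hold, by the symmetry under $c$, on the remaining pairs too. It would then be a relation among the $(1-\varphi)\ov f_i$. Hence $\det\mathbf M\not\equiv0\bmod\pi$. By Weierstrass preparation, $|\chi^{-1}(\det\mathbf M)|$ tends to $1$ as the order of $\chi$ grows. Since $|\chi^{-1}(\mathbf M)b|\geq|\chi^{-1}(\det\mathbf M)|$ when $|b|=1$, the corollary follows.
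\end{proof}

\section{Character sums of overconvergent series}

Put $\eta_n=|\varepsilon_n-1|^{-1}=p^{1/(p^{n-1}(p-1))}$. Let $\CB_n$ be the Banach algebra of Laurent series $\Phi=\sum_i\alpha_iX^i$ over $C$ which converge and are bounded on $\eta_n^{-1}\leq|X|<1$. Its supremum norm is
\[
\|\Phi\|_n=\max\Bigl(\sup_{i\geq0}|\alpha_i|,\ \sup_{i>0}|\alpha_{-i}|\eta_n^{i}\Bigr).
\]
The inclusion and the substitution $X\mapsto(1+X)^p-1$ both map $\CB_n$ to $\CB_{n+1}$ without increasing norms. We write $\partial=(1+X)\,d/dX$.

In this section, $n\geq2r+1$, $\chi$ is a character of $\Gamma$ with kernel $\Gamma_n$, and $\zeta\in C$ is a primitive $p^n$-th root of unity. The function $y\mapsto\chi(1+y)$ is an additive character of $p^{n-r}\BZ_p$. Hence there is a unit $a=a(\zeta)\in\BZ_p^\times$, unique modulo $p^r$, such that
\begin{equation}\label{defa}
\chi(1+y)=\zeta^{-ay}\qquad(y\in p^{n-r}\BZ_p).
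\end{equation}
Note that $a(\zeta^u)\equiv u^{-1}a(\zeta)\bmod p^r$ for $u\in\BZ_p^\times$.

For $x\in\BZ_p$, put $G(x)=\sum_{\gamma\in\Gamma/\Gamma_n}\chi(\gamma)\zeta^{x\gamma}$. Replacing $\gamma$ by $\gamma(1+y)$ multiplies $G(x)$ by $\zeta^{(x-a)y}$. Thus $G(x)=0$ unless $x\in a\Gamma$, in which case $G(x)=\chi^{-1}(x/a)G(a)$. Fourier inversion shows that $G(a)\neq0$. We define
\[
\ell_\zeta(\Phi)=G(a)^{-1}\sum_{\gamma\in\Gamma/\Gamma_n}\chi(\gamma)\,\Phi(\zeta^\gamma-1)\qquad(\Phi\in\CB_n).
\]
If $\Phi=\int(1+X)^xd\mu$ is a bounded power series, these remarks give
\begin{equation}\label{ellmu}
\ell_\zeta(\Phi)=\int_{a\Gamma}\chi^{-1}(x/a)\,d\mu(x).
\end{equation}
The next lemma shows that little is lost when poles are allowed, however large $n$ may be.

\begin{lem}\label{key}
For all $\Phi\in\CB_n$ and all $h\geq0$, we have
\[
|\ell_\zeta(\Phi)|\leq\eta_r\|\Phi\|_n,\qquad
|\ell_\zeta(\partial^h\Phi)-a^h\ell_\zeta(\Phi)|\leq p^{-r}\eta_r\|\Phi\|_n .
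\]
\end{lem}

\begin{proof}
We may assume that $\|\Phi\|_n=1$. Put $q=p^{n-r}$, so that $\eta_n^q=\eta_r$, and put $Y=(1+X)^q-1$. We claim that there is a convergent expansion
\begin{equation}\label{expand}
\Phi=\sum_{m\geq0}\Phi_mY^{-m},\qquad \Phi_m\in\CO_C[[X]][1/p],\qquad \|\Phi_m\|_n\,\eta_r^m\leq\eta_r ,
\end{equation}
with $\|\Phi_m\|_n\eta_r^m\to0$. Indeed, write $X^{-i}=X^{mq-i}X^{-mq}$ with $m=\lceil i/q\rceil$. This gives such an expansion in powers of $X^{-q}$. Next, $X^q=Y-pP$ with $P\in\BZ[X]$, and $|p|\eta_r<1$. Substituting $X^{-q}=Y^{-1}\sum_{l\geq0}(pP/Y)^l$ preserves the bounds, and proves the claim.

At all the points $\zeta^\gamma-1$ with $\gamma\in\Gamma$, the function $Y$ takes the same value $\zeta^q-1$, of absolute value $\eta_r^{-1}$. Hence
\[
\ell_\zeta(\Phi)=\sum_m(\zeta^q-1)^{-m}\ell_\zeta(\Phi_m),
\]
and the first inequality follows from \eqref{ellmu}.

For the second, we have $\partial Y^{-m}=-mq(Y^{-m}+Y^{-m-1})$, and $|q|\eta_r\leq p^{-r}$. Thus $\partial^h\Phi-\sum_m(\partial^h\Phi_m)Y^{-m}$ has an expansion as in \eqref{expand} with the bound $p^{-r}\eta_r$. On measures, $\partial^h$ is multiplication by $x^h$, and $x^h\equiv a^h\bmod p^r$ on $a\Gamma$. So \eqref{ellmu} gives $|\ell_\zeta(\partial^h\Phi_m)-a^h\ell_\zeta(\Phi_m)|\leq p^{-r}\|\Phi_m\|_n$, and the second inequality follows.
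\end{proof}

\section{The local condition at a highly ramified character}

We first state the results of Cherbonnier and Colmez which we need. By \cite{CC1}, the overconvergent submodule $D^\dagger\subset D$ is free of rank $N$ over the ring of integral overconvergent series, and $D^\dagger/\pi D^\dagger=D/\pi D$. Choose a basis $e=(e_1,\dots,e_N)$ of $D^\dagger$ lifting the standard basis in \eqref{Dbar}. Then
\[
\varphi(e)=eU,\qquad U\equiv1\bmod\pi .
\]
Let $j:K_n\to C$ be an embedding, and let $v$ be the prime which it induces. Put
\[
\nu=j|_F,\qquad\zeta=j(\varepsilon_n),\qquad D_j=D_{\dR}(V|_{G_{K_{n,v}}})\otimes_{K_{n,v}\otimes E,\,j}C .
\]
The filtered space $D_j$ depends only on $j|_K$. For $n$ large, the map $\varphi^{-n}$ followed by $j$ gives a map $\iota_j$ with values in $\Fil^0(C((t))\otimes D_j)$. It is defined on any given element of $D^\dagger$ once $n$ is large enough, and it satisfies
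\begin{equation}\label{iota}
\iota_j(fx)=f_{\nu\sigma^{-n}}\bigl(\zeta\exp(t/p^n)-1\bigr)\,\iota_j(x),\qquad
\iota_j(\varphi x)=\iota_{j|K_{n-1}}(x).
\end{equation}
An extension of $j$ to $\ov{\BQ}$ identifies $\Fil^0/t\,\Fil^0$ with $V\otimes_EC$. Suppose that $d_1,\dots,d_N$ is a basis of $D_j$ adapted to the filtration, so that the $t^{h_l}d_l$ form a basis of $\Fil^0$ for suitable integers $h_l$. Then the images of those $t^{h_l}d_l$ with $h_l=h$ span the summand of weight $h$ in \eqref{HT}.

Finally, $D^{\psi=1}\subset D^\dagger$ (\cite{CC2}, \S III.3). Let $z=(z^{(n)})$ be an element of \eqref{font}. The reciprocity law (\cite{CC2}, Th\'eor\`eme IV.2.1) states that, for all large $n$,
\begin{equation}\label{rec}
\exp^*(z^{(n)})_j=p^{-n}\times\bigl(\text{the coefficient of $t^0$ in }\iota_j(z)\bigr)\in D_j .
\end{equation}

\begin{lem}\label{close}
If $f$ is an integral overconvergent series, then $\limsup_n\|f_\nu\|_n\leq1$ for all $\nu$. For all large $n$ and all $j:K_n\to C$, the reduction of $\iota_j(e)$ modulo $t$ is a basis of $T\otimes\CO_C$, congruent to our fixed basis of $T$ modulo the maximal ideal of $\CO_C$.
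\end{lem}

\begin{proof}
The coefficients of $f_\nu$ satisfy $|\alpha_{-i}|\leq\min(1,A\eta_{n_0}^{-i})$ for some $A\geq1$ and some $n_0$. Hence $\|f_\nu\|_n\leq A^{p^{n_0-n}}$ for $n\geq n_0$.

The matrix expressing $e$ in terms of the basis of $T$ is $1+\pi P$, where the entries of $P$ are $\CO$-linear combinations of integral overconvergent Witt vectors. Such a vector has the form $x=\sum_{m\geq0}p^m[x_m]$, where $x_m$ has valuation at least $-A'(m+1)$ for some $A'$. When $p^n>A'$, Fontaine's map $\theta$ sends $\varphi^{-n}(x)$ to an element of valuation at least $-A'p^{-n}$. Thus $\theta\varphi^{-n}(\pi P)$ has absolute value less than $1$ for large $n$, in every embedding.
\end{proof}

We now fix $r$. Put $\delta=|\pi|^{1/3}$. Let $B$ bound the norms, relative to $T\otimes\CO_C$, of all the projections in all the decompositions \eqref{HT}. Such a bound exists, since there are only finitely many of these decompositions up to the action of $G_K$. Neither $B$ nor $e$ depends on $r$. We choose $r$ so large that the second assertion of Lemma \ref{close} holds for $n\geq r$, and that
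\begin{equation}\label{chooser}
\max_\nu\|U_\nu-1\|_r\leq\delta^2,\qquad\eta_r\leq\delta^{-1},\qquad Bp^{-r}\eta_r\leq\delta .
\end{equation}
For this $r$, we choose $z_1,\dots,z_s$ and $g_1,\dots,g_s$ as in \S3.

For each $\tau:K_r\to C$, the basis $\iota_\tau(e)$ modulo $t$ gives an isometry of $C^N$ with $V\otimes_EC$. Let $P_\tau\subset C^N$ correspond to the sum of the summands of positive weight. By Lemma \ref{close},
\begin{equation}\label{redP}
\text{the reduction of }P_\tau\cap\CO_C^N\text{ is }W^1_\tau .
\end{equation}
For $\chi$ with kernel $\Gamma_n$, and $b\in\CO_C^s$, define
\[
z(b,\chi)=\sum_{\gamma\in\Gamma/\Gamma_n}\sum_{i=1}^s\gamma z_i^{(n)}\otimes\chi(\gamma)b_i\ \in\ H^1(G_S(K_n),V)\otimes_EC .
\]

\begin{prop}\label{local}
The following holds for all sufficiently large $n$, all $\chi$ with kernel $\Gamma_n$, and all $b\in\CO_C^s$. Let $j:K_n\to C$ be an embedding, and put $\tau=j|_{K_r}$, $\nu=j|_F$ and $\zeta=j(\varepsilon_n)$. If $\exp^*(z(b,\chi))_j=0$, then the vector $m_{\nu\sigma^{-n},\,a(\zeta)}(b,\chi)$ lies within distance $\delta$ of $P_\tau$.
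\end{prop}

\begin{proof}
Write the element of $D^{\psi=1}$ attached to $z_i$ as $ef_i$, where $f_i$ is a column vector. Then $f_i\equiv g_i\bmod\pi$. By Lemma \ref{close}, all the components of $f_i-g_i$ have norm at most $\delta^2$ in $\CB_n$ for large $n$. We have
\[
ef_i=\varphi^{n-r}(e)\cdot\varphi^{n-r-1}(U)^{-1}\cdots\varphi(U)^{-1}U^{-1}f_i .
\]
Define
\[
\Phi=\sum_ib_i\bigl(\varphi^{n-r-1}(U)^{-1}\cdots U^{-1}f_i\bigr)_{\nu\sigma^{-n}}\in\CB_n^N .
\]
By \eqref{chooser}, each matrix in this product is within $\delta^2$ of the identity in $\CB_n$. The ultrametric inequality therefore gives
\begin{equation}\label{Phi}
\Bigl\|\Phi-\sum_ib_i\,g_{i,\nu\sigma^{-n}}\Bigr\|_n\leq\delta^2,\qquad\|\Phi\|_n\leq1 .
\end{equation}
Put $a=a(\zeta)$ and $y_h=\ell_\zeta(\partial^h\Phi)\in C^N$. From \eqref{Phi}, \eqref{ellmu} and Lemma \ref{key}, we obtain
\begin{equation}\label{est}
|y_0-m_{\nu\sigma^{-n},a}(b,\chi)|\leq\eta_r\delta^2\leq\delta,\qquad|y_h-a^hy_0|\leq p^{-r}\eta_r,\qquad|y_h|\leq\eta_r .
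\end{equation}
It remains to show that $y_0$ is within $\delta$ of $P_\tau$.

Choose an adapted basis $(d_l)$ of $D_\tau$, and write
\[
\iota_\tau(e)=(t^{h_1}d_1,\dots,t^{h_N}d_N)\,Q(t),\qquad Q(t)=\sum_{m\geq0}Q_mt^m\in\mathrm{GL}_N(C[[t]]).
\]
The matrix $Q$ depends only on $\tau$. For $\gamma\in\Gamma$, the embedding $j\gamma$ restricts to $\tau$, and sends $\varepsilon_n$ to $\zeta^\gamma$. By \eqref{iota} and Taylor's formula,
\[
\sum_ib_i\,\iota_{j\gamma}(ef_i)=(t^{h_1}d_1,\dots,t^{h_N}d_N)\,Q(t)\sum_{m\geq0}\frac{t^m}{m!\,p^{nm}}(\partial^m\Phi)(\zeta^\gamma-1).
\]
Multiply this by $\chi(\gamma)$, sum over $\gamma\in\Gamma/\Gamma_n$, and take the coefficient of $t^0$. As $\exp^*$ is Galois equivariant, \eqref{rec} shows that the result is $p^n\exp^*(z(b,\chi))_j$, which is zero. For each $l$ with $h_l=-h\leq0$, the coefficient of $d_l$ gives
\[
\sum_{m=0}^{h}\frac{(Q_{h-m}\,y_m)_l}{m!\,p^{nm}}=0 .
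\]
Multiplying by $h!\,p^{nh}$, and using $|y_m|\leq\eta_r$, we find that $|(Q_0y_h)_l|=O(p^{-n})$. The implied constant is independent of $n$, $\chi$, $b$ and $j$.

Let $\mathrm{pr}_{-h}$ be the projection of $C^N$ onto its summand of weight $-h$. The numbers $(Q_0y)_l$ with $h_l=-h$ are the coordinates of $\mathrm{pr}_{-h}(y)$ in a fixed basis. Hence $|\mathrm{pr}_{-h}(y_h)|\leq\delta$ for large $n$. Since $a$ is a unit, \eqref{est} and \eqref{chooser} now give
\[
|\mathrm{pr}_{-h}(y_0)|\leq\max(\delta,\,Bp^{-r}\eta_r)=\delta\qquad(h\geq0).
\]
As $y_0-\sum_{h\geq0}\mathrm{pr}_{-h}(y_0)$ lies in $P_\tau$, the proposition follows.
\end{proof}

\section{Proof of the boundedness criterion}

We can now prove Theorem \ref{main}. Let $n$ be large, and let $\chi$ have kernel $\Gamma_n$. We claim that
\begin{equation}\label{claim}
\exp^*(z(b,\chi))\neq0\quad\text{whenever }|b|=1 .
\end{equation}
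Suppose that $\exp^*(z(b,\chi))=0$. Let $j$, $\tau$, $\nu$, $\zeta$ be as in Proposition \ref{local}, and put $y=m_{\nu\sigma^{-n},a(\zeta)}(b,\chi)$. Then $y$ is within $\delta$ of $P_\tau$. Replacing $j$ by $jc$ changes $(\tau,\nu,\zeta)$ to $(\tau c,\nu c,\zeta^{-1})$, and we may take $a(\zeta^{-1})=-a(\zeta)$. By \eqref{sym}, the same proposition shows that $-y$ is within $\delta$ of $P_{\tau c}$.

If $|y|>\delta$, we scale $y$ to have norm $1$. By \eqref{redP}, its reduction is then a non-zero element of $W^1_\tau\cap W^1_{\tau c}$, contrary to our hypothesis. Hence $|y|\leq\delta$. But $\nu$ and $\zeta$ can be chosen independently, so that $(\nu\sigma^{-n},a(\zeta)\Gamma)$ runs over all pairs. This contradicts Corollary \ref{large}, and proves \eqref{claim}.

The dimension of $H^0(G_S(K_n),V)$ is at most $N$. That of $H^2(G_S(K_n),V)$ is at most $\dim_kH^2(G_S(K_n),\ov T)$, which is bounded by the proof of Lemma \ref{fw}. Thus only finitely many characters of $\Gamma$ occur in these groups as $n$ varies. For any other character, the Euler characteristic formula over the totally imaginary field $K_r$ shows that the corresponding eigenspace of $H^1(G_S(K_n),V)\otimes_EC$ has dimension $Nd=s$.

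By \eqref{claim}, the classes $z(b,\chi)$ span a subspace of dimension $s$ of the $\chi^{-1}$-eigenspace, on which $\exp^*$ is injective. This subspace must be the whole eigenspace. So, for large $n$, no character with kernel $\Gamma_n$ occurs in $H^1_g(K_n,V)\otimes_EC$. It follows that
\[
H^1_g(K_n,V)=H^1_g(K_n,V)^{\Gamma_{n-1}}=H^1_g(K_{n-1},V),
\]
and Theorem \ref{main} is proved. \qed

\section{Fermat and Dwork hypersurfaces}

\begin{prop}\label{fermat}
Let $Z$ be the hypersurface $x_0^{p^m}+\dots+x_l^{p^m}=0$, with $m\geq1$. For every $w$, the representation $H^w(Z_{\ov{\BQ}},\BQ_p)$ is residually pure of weight $w$ over $K=\BQ(\mu_{p^m})$.
\end{prop}

\begin{proof}
Apart from the primitive cohomology in degree $w=l-1$, only Tate twists of $\BQ_p$ occur. Take $E\supset\mu_{p^m}$. The primitive cohomology is a sum of lines $V_\xi$, on which the group $\mu_{p^m}^{l+1}$ acts by distinct characters $\xi$ (see \cite{De}, \S7). Each line is stable under $G_K$.

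By Weil's formula \cite{We}, a geometric Frobenius at a prime $\mathfrak q\nmid p$ acts on $V_\xi$ by $(N\mathfrak q)^{-1}\prod_{i=0}^l(-G_i)$, where the $G_i$ are Gauss sums of characters of $p$-power order. Both $N\mathfrak q$ and the $-G_i$ are congruent to $1$ at every prime above $p$. By Chebotarev's theorem, any lattice which is a sum of lattices in the lines $V_\xi$ satisfies \eqref{triv}.

Let $h_\tau(\xi)$ be the Hodge--Tate weight of $V_\xi$ at $\tau$. Since $Z$ is defined over $\BQ$, complex conjugation carries $V_\xi$ to $V_{\xi^{-1}}$. By Poincar\'e duality, this last line is $V_\xi^*(-w)$. Hence
\[
h_{\tau c}(\xi)=h_\tau(\xi^{-1})=-w-h_\tau(\xi).
\]
Grading the lines by $h_\tau(\xi)$, we obtain \eqref{pure} for every such lattice.
\end{proof}

We turn to the family \eqref{dwork}. Take $E\supset\mu_p$, and let $\mathbb V$ be the local system with fibres $H^{p-2}(Z_\lambda,E)$ on the line $\lambda^p\neq1$ over $\BQ(\mu_p)$.

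\begin{lem}\label{lattice}
The local system $\mathbb V$ has a lattice $\mathbb T$ such that $\mathbb T/\pi\mathbb T$ is constant, and such that the fibre $\mathbb T_0$ is a sum of lattices in the lines $V_\xi$.
\end{lem}

\begin{proof}
The point $\lambda=0$ splits the arithmetic fundamental group. By the previous proof, $G_{\BQ(\mu_p)}$ acts trivially modulo $\pi$ on any sum of lattices in the $V_\xi$. It is therefore enough to find such a sum which is stable under the topological monodromy, and on which this monodromy is trivial modulo $\pi$.

Let $H\subset\mu_p^p/\mu_p$ be the subgroup on which the product of the coordinates is $1$. It acts on every $Z_\lambda$. Fix an $H$-isotypic part $V'$ of $\mathbb V_0$, of dimension $m$ say, with a basis taken from the lines $V_\xi$. The automorphism $(\zeta_p,1,\dots,1)$ of the family covers a rotation of order $p$ of the $\lambda$-line. It acts on $V'$ by a matrix $A=\mathrm{diag}(\alpha_1,\dots,\alpha_m)$. The $\alpha_i$ are distinct $p$-th roots of unity, because this automorphism and $H$ together generate $\mu_p^p/\mu_p$.

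The singular points of $Z_1$ are ordinary double points, and form a single orbit under $H$. By the Picard--Lefschetz formula, the monodromy about $\lambda=1$ acts on $V'$ by a matrix of the form $\Theta=1+(u_iv_l)_{i,l}$. The monodromy group is generated by the conjugates $A^i\Theta A^{-i}$. For a suitable choice of $\zeta_p$, the matrix $(A\Theta)^p$ is the monodromy along a large circle. This is unipotent. Indeed, the isotypic parts of $\mathbb V$ are pulled back under $\lambda\mapsto\lambda^p$ from hypergeometric local systems whose local eigenvalues at $0$ and $\infty$ lie in $\mu_p$ (\cite{Kz}, \S5). Thus the eigenvalues $\beta_1,\dots,\beta_m$ of $A\Theta$ lie in $\mu_p$.

Evaluating the characteristic polynomial of $A\Theta$ at $\alpha_i$, we get
\[
\prod_{l=1}^m(\alpha_i-\beta_l)=-\alpha_iu_iv_i\prod_{l\neq i}(\alpha_i-\alpha_l).
\]
Hence $|u_iv_i|\leq|1-\zeta_p|$. Rescaling the $i$-th basis vector multiplies $u_i$ and $v_i$ by inverse factors. We can thus arrange that $|u_i|\leq1$ and $|v_i|\leq|1-\zeta_p|$ for all $i$. Then all the $A^i\Theta A^{-i}$ are congruent to $1$ modulo $\pi$, as required.
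\end{proof}

\begin{prop}\label{dw}
Let $K\supset\mu_p$ be an abelian number field. For all $\lambda\in K$ sufficiently close to $0$ in $K\otimes\BQ_p$, and all $w$, the representation $H^w(Z_{\lambda,\ov{\BQ}},\BQ_p)$ of $G_K$ is residually pure of weight $w$.
\end{prop}

\begin{proof}
Only $w=p-2$ needs an argument. By Lemma \ref{lattice}, the lattice $\mathbb T_\lambda$ satisfies \eqref{triv}, and its reduction is canonically identified with that of $\mathbb T_0$. As $\mathbb T_0$ satisfies \eqref{pure}, it suffices to prove the following. If $\tau$ is fixed, and $\lambda_m\to0$ at the prime $v$ induced by $\tau$, then $\mathbb T_{\lambda_m}$ and $\mathbb T_0$ have the same subspaces $W^i_\tau$ for large $m$.

Apply the implicit function theorem to the finite \'etale covers $\mathbb T/\pi^l\mathbb T$, as in \cite{Ki}. For each $l$ and all large $m$, it gives an isomorphism of $G_{K_v}$-modules $\mathbb T_{\lambda_m}/\pi^l\simeq\mathbb T_0/\pi^l$, which reduces to the canonical one modulo $\pi$. Lifting these $\CO$-linearly, we obtain a sequence of representations of $G_{K_v}$ on $\mathbb T_0$, converging uniformly to the representation at $\lambda=0$.

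Together they form a single representation over the Banach algebra of convergent sequences in $E$. Sen's operator is defined for representations over this algebra, and commutes with specialization (\cite{Se}; see also \cite{BC}, \S4.1). So the Sen operators at the $\lambda_m$ converge in $\mathrm{End}(\mathbb T_0)\otimes C$ to the one at $0$. All these operators are semisimple, with eigenvalues in $\{0,-1,\dots,2-p\}$. The projections in \eqref{HT} are fixed polynomials in them, and so converge too. The steps of the Hodge--Tate filtrations therefore converge in the Grassmannian, and their reductions are eventually constant.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
For Theorem \ref{t2}, we choose $\mathcal U$ by applying Proposition \ref{dw} to $K(\mu_p)$. Let $p^m\geq p$ be a common multiple of the degrees of the factors of $Z$. Since $L$ is $p$-admissible, it lies in a Galois $p$-extension $L'$ of an abelian field $K'$. We may assume that $K'$ contains $\mu_{p^m}$ and the parameters $\lambda$. Adjoin to $L'$ the $p^m$-th roots of all the conjugates over $K'$ of the coefficients of the diagonal factors. The extension $L'/K'$ remains Galois of $p$-power degree. Over $L'$, the variety $Z$ now becomes isomorphic to a product $Z'$ of Fermat and Dwork hypersurfaces defined over $K'$.

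By the K\"unneth formula, Propositions \ref{fermat} and \ref{dw}, and Lemma \ref{tensor}, the de Rham representation
\[
V=V_i(Z')\otimes E[\Gal(L'/K')]
\]
of $G_{K'}$ is residually pure of weight $-1$. Theorem \ref{main} bounds the dimension of $H^1_g(K'(\mu_{p^n}),V)$. By Shapiro's lemma, this bounds that of $H^1_g(L'(\mu_{p^n}),V_i(Z))$, and hence that of $H^1_g(L(\mu_{p^n}),V_i(Z))$.

This last group contains $H^1_f$, which proves \eqref{conj}. It also contains the Abel--Jacobi images. Indeed, these are unramified at the primes of good reduction away from $p$, and they lie in $H^1_g$ above $p$ by \cite{NN}, Theorem B. Every cycle over $L(\mu_{p^\infty})$ is defined over some finite layer, so the proof is complete.
\end{proof}

\end{document}
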